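\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\init}{\mathrm{in}}
\newcommand{\scB}{\mathscr{B}}
\newcommand{\scD}{\mathscr{D}}
\newcommand{\scE}{\mathscr{E}}
\newcommand{\scG}{\mathscr{G}}
\newcommand{\scM}{\mathscr{M}}
\newcommand{\scP}{\mathscr{P}}
\newcommand{\scR}{\mathscr{R}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Per}{Per}

\title[The mKdV curve flow from the QGSW equation]{The modified KdV curve flow as a sharp interface limit of the quasi-geostrophic shallow-water equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

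\begin{abstract}
The quasi-geostrophic shallow-water equation is studied as the Rossby deformation radius $\eps$ tends to zero. Formal computations from around 1990 predict that, on the time scale $\eps^{-3}$, a potential vorticity front moves with normal velocity proportional to the arclength derivative of its curvature, so that the curvature solves the modified Korteweg--de Vries equation. We prove this for smooth fronts of arbitrary shape with a monotone cross-front profile, until the limiting curve first touches itself. Only the initial data are subject to hypotheses. The $L^1$ error is $O(\eps)$ for profiles of bounded width and $O(\eps^2)$ for vortex patches, and both rates are optimal.

The proof assigns to each monotone profile a Casimir for which the conserved energy--Casimir functional is a Modica--Mortola functional plus a Fenchel--Young gap.
\end{abstract}

\maketitle

\section{Introduction}

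\subsection{Fronts at small deformation radius}
We consider the \emph{quasi-geostrophic shallow-water equation} (QGSW), also known as the equivalent barotropic or Charney--Hasegawa--Mima equation:
\begin{equation}\label{eq:QGSW}
\partial_{\bar t}\rho+\nabla^\perp\Psi\cdot\nabla\rho=0,\qquad \Delta\Psi-\eps^{-2}\Psi=\rho .
\end{equation}
It is posed on $\Omega=\R^2$ or on a flat torus $\Omega=\mathbb T^2$, and $a^\perp=(-a_2,a_1)$. Here $\rho$ is the potential vorticity of a rotating layer of fluid, $\Psi$ is the stream function, and $\eps>0$ is the Rossby deformation radius. The value $\eps=+\infty$ gives the Euler equation. The opposite regime $\eps\ll1$ models ocean jets and large planetary vortices. There the flow concentrates in jets of width $\eps$ along \emph{fronts}, across which $\rho$ passes from one constant value to another. We normalize these values to $0$ and $1$.

Fronts change shape on the time scale $\eps^{-3}$. With $t=\eps^3\bar t$ and $\phi=-\eps^{-2}\Psi$, equation \eqref{eq:QGSW} becomes
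\begin{equation}\tag{$P_\eps$}\label{eq:Peps}
\begin{cases}
\partial_t\rho_\eps-\dfrac1\eps\Div(\rho_\eps\nabla^\perp\phi_\eps)=0&\text{in }\left]0,+\infty\right[\times\Omega,\\[4pt]
\phi_\eps-\eps^2\Delta\phi_\eps=\rho_\eps&\text{in }\left]0,+\infty\right[\times\Omega,\\
\rho_\eps(0,\cdot)=\rho^\init_\eps&\text{in }\Omega .
\end{cases}
\end{equation}
The thin-jet theory of Pratt \cite{Pra88}, Cushman-Roisin, Pratt and Ralph \cite{CPR93}, and Nycander, Dritschel and Sutyrin \cite{NDS93} predicts that $\rho_\eps(t)$ approaches the characteristic function of a set $E(t)$ whose boundary moves by the local law
\begin{equation}\tag{$P_0$}\label{eq:P0}
V=-\sigma\,\partial_s\kappa\qquad\text{on }\Gamma(t):=\partial E(t).
\end{equation}
In \eqref{eq:P0}, $V$ is the velocity in the direction of the outer unit normal $\nu$, and $s$ is arclength in the direction $\tau=\nu^\perp$. The curvature is defined by $\partial_s\nu=\kappa\tau$, so it is positive for a disc. The constant $\sigma>0$ depends on the profile of the jet.

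The purpose of this paper is to prove this prediction. One difficulty is the separation of time scales: a fluid particle in the jet travels a distance of order $\eps^{-2}$ along the front while the front moves a distance of order one. Another is that \eqref{eq:Peps} has no dissipation and no comparison principle.

\subsection{Connection of \eqref{eq:P0} with the modified KdV equation}\label{sec:mkdv}
Throughout, $E(0)$ is a bounded open subset of $\Omega$ with nonempty $C^\infty$ boundary. It need not be connected, and on the torus its boundary components need not be contractible. Adding a tangential velocity to \eqref{eq:P0} gives
\begin{equation}\label{eq:param}
\partial_t\gamma=\sigma\big(-\kappa_s\,\nu+\tfrac12\kappa^2\tau\big).
\end{equation}
This motion preserves arclength. The tangent angle $\alpha$ and the curvature $\kappa=\alpha_s$ then satisfy \cite{GP91}
\begin{equation}\label{eq:mkdv}
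\partial_t\alpha=\sigma\big(\kappa_{ss}+\tfrac12\kappa^3\big),\qquad
\partial_t\kappa=\sigma\big(\kappa_{sss}+\tfrac32\kappa^2\kappa_s\big).
\end{equation}
The second equation is the modified Korteweg--de Vries equation, which has a unique global smooth solution for smooth periodic data \cite{Bou93}. Integrating the equations for $\alpha$ and $\gamma$ in time produces a global solution of \eqref{eq:param} by immersed closed curves. We denote by $T^\ast\in\left]0,+\infty\right]$ the first time at which these curves fail to be embedded and pairwise disjoint. For $t<T^\ast$ they bound the set $E(t)$. In oceanography, $T^\ast$ is interpreted as the time at which an eddy detaches \cite{RP94}.

\subsection{Outline of the paper}
Section \ref{sec:main} contains the assumptions, the two theorems, and a discussion of earlier work. In Section \ref{sec:energy} we study the energy--Casimir functional and prove that the phases remain separated for all time. In Section \ref{sec:modulated} we modulate this functional and derive \eqref{eq:P0}. Section \ref{sec:patches} gives the sharp rate for vortex patches.

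\section{Main results}\label{sec:main}

\subsection{Assumptions on the profile}
The distribution of potential vorticity across the front is described by a function $q\colon\R\to[0,1]$. We always assume \ref{Q1}, and we use \ref{Q2} only for rates.
\begin{enumerate}[label=\textbf{(Q\arabic*)}]
\item\label{Q1} $q$ is nonincreasing and $\int_\R|r|\,|q(r)-\chi_{\left]-\infty,0\right[}(r)|\,dr<+\infty$.
\item\label{Q2} There is $r_\ast>0$ such that $q=1$ on $\left]-\infty,-r_\ast\right]$ and $q=0$ on $\left[r_\ast,+\infty\right[$.
\end{enumerate}
The potential of the straight front and the coefficient in \eqref{eq:P0} are
\begin{equation}\label{eq:sigma}
Q:=\tfrac12e^{-|\cdot|}\ast q,\qquad \sigma:=\int_\R Q'(r)^2\,dr .
\end{equation}
Thus $Q-Q''=q$, and $Q$ is a decreasing bijection from $\R$ onto $\left]0,1\right[$. \emph{Vortex patches} correspond to $q=\chi_{\left]-\infty,0\right[}$, for which $\sigma=1/4$.

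\subsection{The energy $\scG_\eps$}
Equation \eqref{eq:Peps} conserves $\int\rho\phi\,dx$ and every Casimir $\int f(\rho)\,dx$. We choose $f$ to fit the profile. Let $g:=q\circ Q^{-1}$, with $g(0):=0$ and $g(1):=1$. This function is nondecreasing. For $u,v\in[0,1]$, set
\begin{equation}\label{eq:casimir}
\begin{gathered}
f^\ast(v):=\int_0^vg,\qquad f(u):=\max_{0\le v\le1}\{uv-f^\ast(v)\},\\
W_\ast(v):=\tfrac12v^2-f^\ast(v),\qquad P(u,v):=f(u)-uv+f^\ast(v)\ge0 .
\end{gathered}
\end{equation}
For $\rho\in L^1(\Omega;[0,1])$ and $\phi=(1-\eps^2\Delta)^{-1}\rho$, define
\begin{equation}\label{eq:G}
\scG_\eps[\rho]:=\frac1\eps\int_\Omega f(\rho)-\frac12\rho\phi\,dx .
\end{equation}
Since $\int\rho\phi=\int\phi^2+\eps^2|\nabla\phi|^2$, inserting $f^\ast(\phi)$ gives
\begin{equation}\label{eq:MM}
\scG_\eps[\rho]=\int_\Omega\frac\eps2|\nabla\phi|^2+\frac1\eps W_\ast(\phi)\,dx+\frac1\eps\int_\Omega P(\rho,\phi)\,dx .
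\end{equation}
Lemma \ref{lem:W} shows that $W_\ast$ is a double-well potential. Hence $\scG_\eps$ is a Modica--Mortola functional of $\phi$ plus the gap in the Fenchel--Young inequality.

We take the splitting \eqref{eq:MM} from Rozowski's work on Patlak--Keller--Segel systems \cite{Roz25}. There, $f$ is fixed by the pressure law, the double-well property is a compatibility hypothesis, and the functional is dissipated. Here $f$ is at our disposal, every monotone profile yields a compatible $f$, and the functional is conserved.

\subsection{Weak solutions of \eqref{eq:Peps}}
We have $(1-\eps^2\Delta)^{-1}\rho=J_\eps\ast\rho$, where
\[
J_\eps(z):=\eps^{-2}J(|z|/\eps),\qquad J:=\tfrac1{2\pi}K_0 ,
\]
and $K_0$ is the modified Bessel function. The kernel $J_\eps$ is a probability density on $\R^2$. Functions on the torus are identified with periodic functions on $\R^2$. The symbol $\iint$ denotes integration over $\R^2\times\R^2$, modulo simultaneous lattice translations in the periodic case.

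A \emph{weak solution} is a function $\rho_\eps\in C(\left[0,+\infty\right[;L^1(\Omega))$ with values in $[0,1]$ that satisfies \eqref{eq:Peps} in the sense of distributions, with $\phi_\eps=J_\eps\ast\rho_\eps$. Then $0\le\phi_\eps\le1$ and $\phi_\eps(t)\in W^{2,p}(\Omega)$ for $1<p<\infty$. Since $J$ has a logarithmic singularity, Yudovich's theory \cite{Yud63} provides a unique weak solution for each datum in $L^1(\Omega;[0,1])$; see also \cite{DHR19}.

\subsection{Singular limit of \eqref{eq:Peps} and derivation of \eqref{eq:P0}}
Let $\sd(t,\cdot)$ be the signed distance to $\Gamma(t)$, negative in $E(t)$, and let $|\Gamma(t)|$ be the length of $\Gamma(t)$.
\begin{enumerate}[label=\textbf{(WP)}]
\item\label{WP} The data $\rho^\init_\eps\in L^1(\Omega;[0,1])$ are \emph{well-prepared} if $\rho_\eps^\init\to\chi_{E(0)}$ in $L^1(\Omega)$ and $\limsup_{\eps\to0^+}\scG_\eps[\rho^\init_\eps]\le\sigma|\Gamma(0)|$.
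\end{enumerate}
By Lemma \ref{lem:WP}, this holds whenever $\|\rho^\init_\eps-q(\sd(0,\cdot)/\eps)\|_{L^1}=o(\eps)$. For patches, it holds for any sets, however irregular, that converge to $E(0)$ in measure and in perimeter.

\begin{theorem}\label{thm:main}
Assume \ref{Q1}, and let $E(t)$, $0\le t<T^\ast$, solve \eqref{eq:P0} with $\sigma$ given by \eqref{eq:sigma}. Let $\rho_\eps$ be weak solutions of \eqref{eq:Peps} whose data satisfy \ref{WP}, and let $0<T<T^\ast$.
\begin{enumerate}[label=(\roman*)]
\item\label{thm:sep} (phase separation) Every sequence $\eps_n\to0$ has a subsequence along which, for every $t\ge0$, $\rho_{\eps_n}(t)$ converges in $L^1_{\mathrm{loc}}(\Omega)$ to the characteristic function of a set of perimeter at most $|\Gamma(0)|$.
\item\label{thm:conv} (convergence to \eqref{eq:P0}) As $\eps\to0^+$, both $\rho_\eps$ and $\phi_\eps$ converge to $\chi_{E(\cdot)}$ in $C([0,T];L^1(\Omega))$. For each $t\in[0,T]$, the measures $\eps\nabla\phi_\eps\otimes\nabla\phi_\eps\,dx$ converge weakly-$\ast$ to $\sigma\,\nu\otimes\nu\,\mathcal H^1\llcorner\Gamma(t)$.
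\item\label{thm:rate} (rate) If \ref{Q2} holds and $\rho^\init_\eps=q(\sd(0,\cdot)/\eps)$, then there is $C>0$ such that, for small $\eps$,
\[
\sup_{0\le t\le T}\|\rho_\eps(t)-\chi_{E(t)}\|_{L^1(\Omega)}\le C\eps .
\]
\end{enumerate}
\end{theorem}

If $q$ is not a step function with values in $\{0,1\}$, the rate in \ref{thm:rate} is optimal. Indeed, the error is bounded below by the conserved quantity $\int\rho_\eps(1-\rho_\eps)\,dx$, which is then of order $\eps$. For patches one gains a full power of $\eps$.

\begin{theorem}[vortex patches]\label{thm:patch}
Let $E(t)$, $0\le t<T^\ast$, solve \eqref{eq:P0} with $\sigma=1/4$. Let $\chi_{E_\eps(t)}$ be the weak solution of \eqref{eq:Peps} with $E_\eps(0)=E(0)$. For every $0<T<T^\ast$ there is $C>0$ such that, for small $\eps$,
\begin{equation}\label{eq:patchrate}
\sup_{0\le t\le T}|E_\eps(t)\triangle E(t)|\le C\eps^2 .
\end{equation}
If $\kappa_{ss}+\frac12\kappa^3$ is nonconstant on some component of $\Gamma(0)$, then the left-hand side is also at least $c\eps^2$ for some $c>0$ and all small $\eps$.
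\end{theorem}

After $T^\ast$ the solution of \eqref{eq:param} need not bound a set. Part \ref{thm:sep} of Theorem \ref{thm:main} still applies, but we do not identify the limit there. We also do not treat the full shallow-water system, for which the thin-jet law has likewise been derived formally.

\subsection{Relationship to prior work}
The derivations of \eqref{eq:P0} in \cite{Pra88,CPR93,NDS93} are formal expansions. The law has since been used to interpret simulations of QGSW turbulence \cite{BD19}. The rigorous theory of QGSW patches includes rotating solutions \cite{DHR19}, quasi-periodic solutions near discs \cite{HR21}, and global solutions near a straight front \cite{YZ24}. We know of no earlier proof of convergence to \eqref{eq:P0}, even for patches and short times.

With the quadratic coupling used here, the splitting of \cite{Roz25} builds on Mellet \cite{Mel24} and Mellet and Rozowski \cite{MR24}. These three papers derive gradient flows of the perimeter, assuming that the energies converge at positive times. In fluid mechanics, Wolansky and Ghil \cite{WG98} used Legendre transforms of Casimirs to prove stability of steady flows. Bouchet and Sommeria \cite{BS02} observed that statistical equilibria at small deformation radius minimize a functional of Modica--Mortola type. We use the same structure far from equilibrium.

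The relative energy \eqref{eq:rel} is that of Fischer, Laux and Simon \cite{FLS20} for the Allen--Cahn equation, with the gap $P$ added. The idea of testing a conservative geometric flow against an extension of the tangent or normal of a smooth solution is due to Jerrard and Smets \cite{JS15}, who treated the binormal flow. Jerrard and Seis \cite{JS17} applied it to vortex filaments in the Euler equation, under the hypothesis that the vorticity stays concentrated. In our problem, concentration follows from \eqref{eq:MM}. The main new construction is Lemma \ref{lem:ext}, which makes all first-order error terms cancel without help from dissipation.

For patches we also use the calibrations of nonlocal perimeters found by Cabr\'e \cite{Cab20} and Pagliari \cite{Pag20}. The expression $\kappa_{ss}+\frac12\kappa^3$ is, up to a factor, the first variation of the elastica energy. That energy appears as the correction to the perimeter in a related static problem studied by Muratov, Novaga and Simon \cite{MNS25}.

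\section{The energy $\scG_\eps$ and phase separation}\label{sec:energy}

We drop the subscript $\eps$ from $\rho_\eps$ and $\phi_\eps$ when no confusion can arise.

\subsection{The dual potential and well-prepared data}

\begin{lemma}[the potential $W_\ast$]\label{lem:W}
Assume \ref{Q1}.
\begin{enumerate}[label=(\roman*)]
\item $W_\ast(Q)=\frac12(Q')^2$. In particular, $W_\ast>0$ on $\left]0,1\right[$ and $W_\ast(0)=W_\ast(1)=0$.
\item The function $h:=\sqrt{2W_\ast}$ is $1$-Lipschitz, and $F(v):=\int_0^vh$ is an increasing bijection from $[0,1]$ onto $[0,\sigma]$.
\item $f$ is $1$-Lipschitz, $f(0)=0$, and $P(q(r),v)=\int_{Q(r)}^v\big(g(v')-q(r)\big)\,dv'$.
\item Assume \ref{Q2}, and let $v_0:=Q(r_\ast)$ and $v_1:=Q(-r_\ast)$. Then
\begin{align*}
g(v)&=0,& h(v)&=v,& P(u,v)&\ge u(v_0-v)&&\text{if }v\le v_0,\\
g(v)&=1,& h(v)&=1-v,& P(u,v)&\ge(1-u)(v-v_1)&&\text{if }v\ge v_1 .
\end{align*}
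\end{enumerate}
\end{lemma}

\begin{proof}
We have $Q'=\frac12e^{-|\cdot|}\ast Dq$, where $-Dq$ is a probability measure. Hence $-\frac12\le Q'<0$, $Q'(\pm\infty)=0$, and $|Q''|\le|Q'|$ a.e.

(i): Both sides vanish at $+\infty$, and both have derivative $(Q-q)Q'$ a.e.

(ii): By (i), $h(Q)=-Q'$. So $|h'(Q)|=|Q''/Q'|\le1$ a.e., and $F(1)=\int(Q')^2=\sigma$.

(iii): The function $f$ is a maximum of affine functions with slopes in $[0,1]$, and $f(0)=-\min f^\ast=0$. Since $g$ is nondecreasing and $g(Q(r))=q(r)$, the maximum defining $f(q(r))$ is attained at $Q(r)$. This gives the formula for $P$.

(iv): The values of $g$ follow from its definition. Together with $W_\ast(0)=W_\ast(1)=0$, they give the values of $h$. The bounds on $P$ follow from $f(u)\ge uv_i-f^\ast(v_i)$ for $i=0,1$.
\end{proof}

For patches, $f^\ast(v)=(v-\frac12)_+$ and $f(u)=u/2$. In this case, every integrable characteristic function $\chi$ satisfies
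\begin{equation}\label{eq:Gpatch}
\scG_\eps[\chi]=\frac1{4\eps}\iint J_\eps(x-y)\,|\chi(x)-\chi(y)|\,dx\,dy .
\end{equation}

\begin{lemma}[well-prepared data]\label{lem:WP}
Condition \ref{WP} holds in each of the following cases.
\begin{enumerate}[label=(\roman*)]
\item $0\le\rho_\eps^\init\le1$ and $\|\rho^\init_\eps-q(\sd(0,\cdot)/\eps)\|_{L^1}=o(\eps)$.
\item $q=\chi_{\left]-\infty,0\right[}$ and $\rho^\init_\eps=\chi_{A_\eps}$, where $|A_\eps\triangle E(0)|\to0$ and $\Per(A_\eps)\to|\Gamma(0)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i): By \eqref{eq:G}, $\scG_\eps$ is $(2/\eps)$-Lipschitz on $L^1(\Omega;[0,1])$. We may therefore assume $\rho^\init_\eps=q(\sd/\eps)$. The set $\{\sd=r\}$ lies in the image of $\gamma+r\nu$, so its length is at most $C(1+|r|)$. The coarea formula and \ref{Q1} give $\|\rho^\init_\eps-\chi_{E(0)}\|_{L^1}\le C\eps$.

For fixed $\rho$, the right-hand side of \eqref{eq:MM} is a convex quadratic functional of $\phi$, and its minimizer is $J_\eps\ast\rho$. Using $Q(\sd/\eps)$ as a competitor and applying Lemma \ref{lem:W}, we obtain
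\[
\scG_\eps[\rho_\eps^\init]\le\int_\R Q'(r)^2\,\mathcal H^1(\{\sd=\eps r\})\,dr\longrightarrow\sigma|\Gamma(0)| .
\]
The limit follows by dominated convergence, because $\int(1+|r|)|Q'|\,dr<\infty$.

(ii): For a set $A$ of finite perimeter, $\int|\chi_A(x+z)-\chi_A(x)|\,dx\le\int_{\partial^\ast A}|z\cdot\nu|\,d\mathcal H^1$. Also $\int J_\eps(z)|z\cdot\nu|\,dz=\eps\int\frac12e^{-|r|}|r|\,dr=\eps$. So \eqref{eq:Gpatch} gives $\scG_\eps[\chi_A]\le\frac14\Per(A)$.
\end{proof}

\subsection{Conservation laws}
For a vector field $B$ we write $DB=(\partial_jB_i)_{i,j}$.

\begin{lemma}[conservation and weak formulation]\label{lem:cons}
Let $\rho$ be a weak solution of \eqref{eq:Peps}. Then $\int\rho\,dx$, $\int\rho(1-\rho)\,dx$ and $\scG_\eps[\rho]$ are constant in time. In particular, patches remain patches. Let $\zeta$ be smooth on $[0,T]\times\Omega$ and constant outside a compact set, and let $B:=\nabla^\perp\zeta$. Then $t\mapsto\int\rho\zeta\,dx$ is Lipschitz and
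\begin{equation}\label{eq:weak}
\frac d{dt}\int_\Omega\rho\zeta\,dx-\int_\Omega\rho\,\partial_t\zeta\,dx
=\frac1\eps\int_\Omega\rho\,B\cdot\nabla\phi\,dx
=\eps\int_\Omega\nabla\phi\cdot DB\,\nabla\phi\,dx .
\end{equation}
\end{lemma}

\begin{proof}
For fixed $\eps$, the velocity $-\eps^{-1}\nabla^\perp\phi$ is divergence-free and bounded in $L^\infty\cap H^1$, locally uniformly in time. Bounded integrable solutions of the transport equation with such a velocity are renormalized \cite{DL89}. Hence $\int\Theta(\rho)\,dx$ is constant for every Lipschitz $\Theta$ with $\Theta(0)=0$. Moreover, $t\mapsto\rho(t)$ is Lipschitz with values in $H^{-1}$, so
\[
\frac d{dt}\int\rho\phi\,dx=2\langle\partial_t\rho,\phi\rangle=-\frac2\eps\int\rho\,\nabla^\perp\phi\cdot\nabla\phi\,dx=0 .
\]
The first equality in \eqref{eq:weak} is the equation tested with $\zeta$, where conservation of mass accounts for the constant. For the second, substitute $\rho=\phi-\eps^2\Delta\phi$ and integrate by parts. The terms $B\cdot\nabla(\phi^2)$ and $B\cdot\nabla|\nabla\phi|^2$ integrate to zero because $\Div B=0$.
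\end{proof}

\subsection{Phase separation (Proof of Theorem \ref{thm:main}-\ref{thm:sep})}
By \eqref{eq:MM} and \eqref{eq:weak}, for each $\theta\in C_c^\infty(\Omega)$ the functions $t\mapsto\int\rho_{\eps_n}\theta\,dx$ are uniformly Lipschitz. A diagonal argument gives a subsequence along which $\rho_{\eps_n}(t)$ converges weakly-$\ast$ in $L^\infty$ to some $\rho_0(t)$, for every $t\ge0$. Since $\phi_\eps-\rho_\eps=\eps^2\Delta\phi_\eps$, the functions $\phi_{\eps_n}(t)$ have the same weak limit.

Set $\psi_\eps:=F(\phi_\eps)$. Young's inequality and \eqref{eq:MM} give $\int|\nabla\psi_\eps(t)|\,dx\le\scG_\eps[\rho_\eps^\init]$. Thus $\psi_{\eps_n}(t)$ is precompact in $L^1_{\mathrm{loc}}$. Because $F^{-1}$ is continuous, $\phi_{\eps_n}(t)\to\rho_0(t)$ in $L^1_{\mathrm{loc}}$. The bound $\int W_\ast(\phi_\eps)\,dx\le C\eps$ forces $\rho_0(t)=\chi_A$ for some set $A$. Lower semicontinuity and \ref{WP} give $\sigma\Per(A)\le\sigma|\Gamma(0)|$. Finally, $|\rho_\eps-\chi_A|=(1-2\chi_A)(\rho_\eps-\chi_A)$, so the weak convergence of $\rho_{\eps_n}(t)$ implies convergence in $L^1_{\mathrm{loc}}$.\qed

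\section{Derivation of the curve flow}\label{sec:modulated}

Fix $T<T^\ast$. From now on, $C$ and $c$ are positive constants that may depend on $q$, on $T$, on the solution of \eqref{eq:P0}, and on a bound for $\scG_\eps[\rho^\init_\eps]+\|\rho_\eps^\init\|_{L^1}$. They do not depend on $\eps$ or on $t\in[0,T]$.

\subsection{Extension of the normal and of the velocity}
Choose $0<\delta<1/6$ such that $6\delta\max|\kappa|\le1/10$ and such that $\{|\sd|\le6\delta\}$ lies in a smooth tubular neighborhood of $\Gamma(t)$ for all $t\in[0,T]$. Extend $\kappa$ to this neighborhood so that it is constant along normals. Put $\ell:=\min\{|\sd|,1\}$.

Let $\eta\in C_c^\infty(\left]-2\delta,2\delta\right[)$ satisfy $0\le\eta(r)\le1-r^2$ on its support, with $\eta(r)=1-r^2$ near $0$. Let $\beta$ be a smooth function of $\sd$ with values in $[0,1]$, equal to $1$ on $\{|\sd|\le\delta\}$ and supported in $\{|\sd|<2\delta\}$. With $c_1:=1+\frac32\sigma\max\kappa^2$, define
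\begin{equation}\label{eq:fields}
\begin{gathered}
\xi:=\eta(\sd)\nabla\sd,\qquad
\vartheta:=\beta\,\big(c_1-\tfrac32\sigma\kappa^2\big)\,\sd+(1-\beta)\sign\sd,\\
\zeta:=\sigma\Div\xi-\vartheta,\qquad B:=\nabla^\perp\zeta,\qquad D_t:=\partial_t+B\cdot\nabla .
\end{gathered}
\end{equation}
These fields are smooth, and
\begin{equation}\label{eq:weights}
1-|\xi|^2\ge\ell^2,\qquad \vartheta\sign\sd\ge\ell .
\end{equation}
The term $-\frac32\sigma\kappa^2$ in $\vartheta$ is chosen so that $B$ does not stretch the curve.

\begin{lemma}[transport of the extensions]\label{lem:ext}
The flow of $B$ carries $E(0)$ to $E(t)$ and preserves arclength on the boundary. Moreover,
\begin{equation}\label{eq:ext}
|D_t\vartheta|\le C\ell,\qquad|D_t\xi+DB^{\top}\xi|\le C\ell,\qquad|\xi\cdot D_t\xi|\le C\ell^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\Div\xi=\eta'(\sd)+\eta(\sd)\kappa/(1+\kappa\sd)$. Hence, on $\Gamma$,
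\[
\zeta=\sigma\kappa,\qquad
\partial_\nu\zeta=-\sigma(2+\kappa^2)-c_1+\tfrac32\sigma\kappa^2=\tfrac\sigma2\kappa^2-c_2,
\]
where $c_2:=c_1+2\sigma$. It follows that
\[
B=(\partial_\nu\zeta)\,\tau-(\partial_s\zeta)\,\nu=\big(\tfrac\sigma2\kappa^2-c_2\big)\tau-\sigma\kappa_s\,\nu\qquad\text{on }\Gamma .
\]
Thus $B\cdot\nu=V$, and $\tau\cdot DB\,\tau=\tau\cdot\partial_sB=\sigma\kappa\kappa_s-\sigma\kappa\kappa_s=0$. This proves the first assertion. It also shows that $D_t\sd=D_t\vartheta=0$ on $\Gamma$, which gives the first estimate. The third estimate follows from $\xi\cdot D_t\xi=\eta(\sd)\eta'(\sd)D_t\sd$ and $\eta'(0)=0$.

On $\Gamma$ we have
\[
D_t\xi+DB^\top\xi=D_t\nabla\sd+DB^\top\nabla\sd=\nabla(D_t\sd).
\]
The tangential component of this vector vanishes because $D_t\sd=0$ on $\Gamma$. Since $|\nabla\sd|=1$ and $\Div B=0$, its normal component is $\nu\cdot DB\,\nu=-\tau\cdot DB\,\tau=0$. The second estimate follows.
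\end{proof}

\subsection{The relative energy}
Recall that $\psi=F(\phi)$, and set $Z:=\eps\nabla\phi+h(\phi)\xi$. We define
\begin{equation}\label{eq:rel}
\scE:=\scG_\eps[\rho]-\int_\Omega\psi\Div\xi\,dx,\qquad
\scB:=\int_\Omega(\rho-\chi_E)\,\vartheta\,dx .
\end{equation}
Integrating by parts and completing the square in \eqref{eq:MM}, we find
\begin{equation}\label{eq:squares}
\scE=\frac1{2\eps}\int_\Omega|Z|^2+(1-|\xi|^2)\,h(\phi)^2+2P(\rho,\phi)\,dx .
\end{equation}

\begin{lemma}[coercivity]\label{lem:coercive}
We have $0\le\scE\le C$ and $\int|\rho-\chi_E|\,\ell\,dx\le\scB\le C$. Moreover,
\begin{gather}
\int_\Omega|Z|^2+h(\phi)|Z|+(1-|\xi|^2)h(\phi)^2+P(\rho,\phi)\,dx\le C\eps\sqrt{\scE},\label{eq:linear}\\
\|\rho-\chi_E\|_{L^1}\le C\sqrt{\scB},\qquad\|\phi-\chi_E\|_{L^1}\le C(\sqrt\scB+\eps).\label{eq:L1}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq:squares}, $\scE\ge0$, and $\int|\nabla\psi|\le\scG_\eps[\rho]$ gives $\scE\le2\scG_\eps[\rho]$. Estimate \eqref{eq:linear} then follows from \eqref{eq:squares}, the bound $\int h(\phi)^2\le2\eps\scG_\eps[\rho]$, and the Cauchy--Schwarz inequality.

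Since $0\le\rho\le1$, we have $(\rho-\chi_E)\sd\ge0$. The bounds on $\scB$ follow from this, \eqref{eq:weights} and conservation of mass. For $0<r\le1$,
\[
\|\rho-\chi_E\|_{L^1}\le|\{|\sd|\le r\}|+\scB/r\le Cr+\scB/r .
\]
Optimizing in $r$ and using $\scB\le C$ proves the first part of \eqref{eq:L1}. For the second, write $\phi-\chi_E=J_\eps\ast(\rho-\chi_E)+(J_\eps\ast\chi_E-\chi_E)$. The last term has $L^1$ norm at most $C\eps|\Gamma|$.
\end{proof}

The equation gives the time derivative of linear functionals of $\rho$, whereas $\scE$ involves $\psi$. The next lemma estimates the difference
\[
\scR[\theta]:=\int_\Omega(\sigma\rho-\psi)\,\theta\,dx .
\]

\begin{lemma}[replacement of $\psi$ by $\sigma\rho$]\label{lem:replace}
Let $\theta$ range over a bounded set of $C^2$ functions supported in $\{|\sd|\le2\delta\}$.
\begin{enumerate}[label=(\roman*)]
\item As $\eps\to0^+$, $\scR[\theta]\to0$ uniformly in $\theta$ and $t$.
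\item If \ref{Q2} holds, there is a number $\mu$, independent of $\eps$, $t$ and $\theta$, such that
\[
\Big|\scR[\theta]-\eps\mu\int_{\Gamma}\theta\,ds\Big|\le C\eps\big(\eps+\sqrt{\scE+\scB}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i): First, $\int(\rho-\phi)\theta=-\eps^2\int\phi\Delta\theta=O(\eps^2)$. Next, the continuous function $\sigma v-F(v)$ vanishes at both zeros of $W_\ast$. So for every $a>0$ there is $C_a$ with $|\sigma v-F(v)|\le a+C_aW_\ast(v)$. Therefore $|\scR[\theta]|\le C(\eps^2+a+C_a\eps)$. Let $\eps\to0$ and then $a\to0$.

(ii): Fix $\Lambda\in C_c^\infty(\left]0,1\right[;[0,1])$ equal to $1$ near $[v_0,v_1]$. By Lemma \ref{lem:W}(iv),
\[
(1-\Lambda(\phi))\,|\rho-g(\phi)|\le CP(\rho,\phi).
\]
On the remaining part of $\rho$ we use the elliptic equation:
\[
\int\theta\Lambda(\phi)\rho=\int\theta\big(\Lambda(\phi)\phi+\eps^2\Lambda'(\phi)|\nabla\phi|^2\big)+\eps^2\int\Lambda(\phi)\nabla\phi\cdot\nabla\theta .
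\]
The field $\Lambda(\phi)\nabla\phi$ is the gradient of a bounded function, so the last term is $O(\eps^2)$ after another integration by parts. In addition,
\[
\eps^2|\nabla\phi|^2-h(\phi)^2=|Z|^2-2h(\phi)Z\cdot\xi-(1-|\xi|^2)h(\phi)^2 .
\]
Combining these facts with \eqref{eq:linear} yields
\[
\scR[\theta]=\int\theta N(\phi)\,dx+O(\eps^2+\eps\sqrt\scE),
\]
where
\[
N(v):=\sigma\big(v\Lambda(v)+\Lambda'(v)h(v)^2+(1-\Lambda(v))g(v)\big)-F(v).
\]
The function $N$ is continuous. It equals $-v^2/2$ near $0$ and $(1-v)^2/2$ near $1$, so $|N|\le Ch^2$. Hence $M(v):=\int_0^vN/h$ is $C^1$ and $|M'|\le Ch$. By the definition of $Z$,
\[
N(\phi)=M'(\phi)\big[(1-|\xi|^2)h(\phi)+\xi\cdot Z\big]-\eps\,\xi\cdot\nabla M(\phi).
\]
Using \eqref{eq:linear} again, we obtain
\[
\int\theta N(\phi)\,dx=\eps\int M(\phi)\Div(\theta\xi)\,dx+O(\eps\sqrt\scE).
\]
Set $\mu:=M(1)$. Then $|M(\phi)-\mu\chi_E|\le C|\phi-\chi_E|$, and $\int_E\Div(\theta\xi)\,dx=\int_\Gamma\theta\,ds$. The claim now follows from \eqref{eq:L1}.
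\end{proof}

\subsection{Evolution of the modulated energy}
The quantity that we differentiate is
\begin{equation}\label{eq:M}
\scM:=\scG_\eps[\rho]-\int_\Omega\rho\,\zeta\,dx-\int_E\vartheta\,dx=\scE+\scB-\scR[\Div\xi].
\end{equation}

\begin{proposition}[modulated energy inequality]\label{prop:evolution}
For a.e.\ $t\in[0,T]$,
\[
\frac{d}{dt}\scM\le C(\scE+\scB)-\scR[D_t\Div\xi].
\]
\end{proposition}

\begin{proof}
Let $X:=D_t\xi-DB\,\xi$. Since $\Div B=0$, we have $\Div X=D_t\Div\xi$. Since $B\cdot\nabla\zeta=0$, it follows that
\[
\partial_t\zeta=D_t\zeta=\sigma\Div X-D_t\vartheta .
\]
By Lemma \ref{lem:ext}, $\frac d{dt}\int_E\vartheta=\int_ED_t\vartheta$. Lemma \ref{lem:cons} therefore gives
\[
\frac d{dt}\scM=-\sigma\int\rho\Div X\,dx-\eps\int\nabla\phi\cdot DB\,\nabla\phi\,dx+\int(\rho-\chi_E)D_t\vartheta\,dx .
\]
The last integral is at most $C\scB$ by \eqref{eq:ext}. The first term equals $\int h(\phi)\nabla\phi\cdot X\,dx-\scR[\Div X]$. Substituting $\eps\nabla\phi=Z-h\xi$, with $h=h(\phi)$, we find
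\[
h\nabla\phi\cdot X-\eps\nabla\phi\cdot DB\,\nabla\phi
=\frac1\eps\Big[-Z\cdot DB\,Z+hZ\cdot(D_t\xi+DB^\top\xi)-h^2\,\xi\cdot D_t\xi\Big].
\]
By \eqref{eq:ext}, the right-hand side is at most $C\eps^{-1}(|Z|^2+\ell^2h^2)$. By \eqref{eq:weights} and \eqref{eq:squares}, its integral is at most $C\scE$.
\end{proof}

\subsection{Convergence (Proof of Theorem \ref{thm:main}-\ref{thm:conv})}
Condition \ref{WP} gives
\[
\limsup_{\eps\to0^+}\scM(0)\le\sigma|\Gamma(0)|-\sigma\int_{E(0)}\Div\xi\,dx=0 .
\]
We integrate Proposition \ref{prop:evolution} in time and apply Lemma \ref{lem:replace}(i) to both remainders. This yields
\[
(\scE+\scB)(t)\le o(1)+C\int_0^t(\scE+\scB)\,dt',
\]
uniformly on $[0,T]$. By Gronwall's lemma, $\scE+\scB\to0$ uniformly. The convergence of $\rho_\eps$ and $\phi_\eps$ follows from \eqref{eq:L1}.

For the last assertion, write $\eps\nabla\phi\otimes\nabla\phi=Z\otimes\nabla\phi-\xi\otimes\nabla\psi$. The first term has $L^1$ norm at most $C\sqrt\scE$. The functions $\psi$ converge to $\sigma\chi_E$ in $L^1$ and have bounded variation uniformly in $\eps$. So $-\nabla\psi\,dx$ converges weakly-$\ast$ to $\sigma\nu\,\mathcal H^1\llcorner\Gamma$. Since $\xi=\nu$ on $\Gamma$, the proof is complete.\qed

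\subsection{The rate (Proof of Theorem \ref{thm:main}-\ref{thm:rate})}
Put $Y:=\scE+\scB$.

\textbf{Step 1:} (Stability) The integral $\int_\Gamma\Div\xi\,ds=\int_\Gamma\kappa\,ds$ belongs to $2\pi\mathbb Z$, so it is constant in time. The flow of $B$ preserves arclength on $\Gamma$, and hence
\[
\int_\Gamma D_t\Div\xi\,ds=\frac d{dt}\int_\Gamma\Div\xi\,ds=0 .
\]
Integrate Proposition \ref{prop:evolution}, and use \eqref{eq:M} and Lemma \ref{lem:replace}(ii). All terms containing $\mu$ cancel, and we are left with
\[
Y(t)\le Y(0)+C\eps\big(\eps+\sqrt{Y(0)}+\sqrt{Y(t)}\big)+C\int_0^t(Y+\eps^2)\,dt' .
\]
Young's inequality and Gronwall's lemma give $Y(t)\le C(Y(0)+\eps^2)$. By \eqref{eq:L1}, it remains to show that $Y(0)\le C\eps^2$.

\textbf{Step 2:} (Initial data) Let $t=0$. Since $\rho=\chi_E$ outside $\{|\sd|\le r_\ast\eps\}$, we have $\scB\le C\eps^2$. By \ref{Q2}, the functions $Q-\chi_{\left]-\infty,0\right[}$, $Q'$ and $Q''$ are $O(e^{-|r|})$. Set $\tilde\phi:=\chi_E+\beta\,(Q(\sd/\eps)-\chi_E)$. Then
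\[
\tilde\phi-\eps^2\Delta\tilde\phi-\rho=-\eps\beta\,Q'(\sd/\eps)\Delta\sd+O(e^{-c/\eps}),
\]
and both sides are supported in $\{|\sd|\le2\delta\}$. Convolving with $J_\eps$, and testing with $\tilde\phi-\phi$, we obtain
\begin{equation}\label{eq:initial}
\|\phi-\tilde\phi\|_{L^\infty}\le C\eps,\qquad
\int|\phi-\tilde\phi|^2+\eps^2|\nabla(\phi-\tilde\phi)|^2\,dx\le C\eps^3 .
\end{equation}
Because $h(Q)=-Q'$, the first two terms in \eqref{eq:squares}, evaluated at $\tilde\phi$, contribute at most
\[
\frac C\eps\int_{\{|\sd|\le\delta\}}\sd^2e^{-2|\sd|/\eps}\,dx+Ce^{-c/\eps}\le C\eps^2 .
\]
By \eqref{eq:initial} and the Lipschitz continuity of $h$, the same bound holds for $\phi$.

It remains to estimate $P(\rho,\phi)$, for which we use Lemma \ref{lem:W}(iii) and $|\phi-Q(\sd/\eps)|\le C\eps$. Where $|\sd|\ge(r_\ast+1)\eps$, the function $g$ is constant between $Q(\sd/\eps)$ and $\phi$ for small $\eps$, so $P(\rho,\phi)=0$. Elsewhere $|Q^{-1}(\phi)-\sd/\eps|\le C\eps$, and so
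\[
P(\rho,\phi)\le C\eps\,\big[q(\sd/\eps-C\eps)-q(\sd/\eps+C\eps)\big].
\]
The bracket has integral $O(\eps^2)$ over this region, because $q$ is monotone and bounded. Hence $\eps^{-1}\int P(\rho,\phi)\,dx\le C\eps^2$.\qed

\section{The sharp rate for vortex patches (Proof of Theorem \ref{thm:patch})}\label{sec:patches}

The relative energy \eqref{eq:squares} is of order $\eps^2$ even when $\rho=\chi_E$, so it cannot give \eqref{eq:patchrate}. We replace it by a quantity that vanishes at $\chi_E$. In this section $\scG_\eps$ is given by \eqref{eq:Gpatch}, and $\chi$ denotes any characteristic function with $\int\chi\,dx=|E(0)|$. We keep $\delta$, $\ell$, $\beta$, $\vartheta$ and $\scB$ from Section \ref{sec:modulated}, but choose $\zeta$ and $B$ anew.

\subsection{Nonlocal calibration}
Let $B$ be a smooth, compactly supported, divergence-free vector field, which may depend smoothly on time. Constants may now depend on $B$. Set
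\begin{gather*}
k_B(x,y):=\nabla J_\eps(x-y)\cdot(B(x)-B(y)),\\
\scP_B[\chi]:=\frac1{4\eps}\iint k_B(x,y)\,|\chi(x)-\chi(y)|\,dx\,dy .
\end{gather*}
The kernel $k_B$ is symmetric, and $\int k_B(x,y)\,dy=0$ because $\Div B=0$. Using $|\chi(x)-\chi(y)|=\chi(x)+\chi(y)-2\chi(x)\chi(y)$, we obtain
\begin{equation}\label{eq:stress}
\frac1\eps\int_\Omega\chi\,B\cdot\nabla(J_\eps\ast\chi)\,dx=\frac1{2\eps}\iint k_B(x,y)\chi(x)\chi(y)\,dx\,dy=-\scP_B[\chi].
\end{equation}

Let $\tilde\beta$ be a smooth function of $\sd$ with values in $[0,1]$, equal to $1$ on $\{|\sd|\le4\delta\}$ and supported in $\{|\sd|<5\delta\}$. Following \cite{Cab20,Pag20}, for $b\in\{\beta,\tilde\beta\}$ we define
\begin{gather*}
\Xi_b(x,y):=b(x)b(y)\sign(\sd(y)-\sd(x)),\\
e_b(x,y):=|\chi(x)-\chi(y)|-\Xi_b(x,y)(\chi(x)-\chi(y))\ge0 .
\end{gather*}
Since $\Xi_b$ is antisymmetric,
\begin{equation}\label{eq:calibration}
\scG_\eps[\chi]=\scD[\chi]+\int\chi H_\eps\,dx,\qquad
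\scP_B[\chi]=\scD_B[\chi]+\int\chi H_{B,\eps}\,dx,
\end{equation}
where
\begin{align*}
\scD[\chi]&:=\frac1{4\eps}\iint J_\eps(x-y)\,e_\beta\,dx\,dy,&
H_\eps(x)&:=\frac1{2\eps}\int_{\R^2}J_\eps(x-y)\,\Xi_\beta(x,y)\,dy,\\
\scD_B[\chi]&:=\frac1{4\eps}\iint k_B\,e_{\tilde\beta}\,dx\,dy,&
H_{B,\eps}(x)&:=\frac1{2\eps}\int_{\R^2}k_B(x,y)\,\Xi_{\tilde\beta}(x,y)\,dy .
\end{align*}
For $\chi=\chi_E$, both $e_\beta$ and $e_{\tilde\beta}$ vanish a.e.\ on $\{|x-y|\le\delta\}$. As $J$ and $J'$ decay exponentially,
\begin{equation}\label{eq:expsmall}
\scD[\chi_E]+|\scD_B[\chi_E]|\le Ce^{-c/\eps}.
\end{equation}
Similarly, for $x\in\Gamma$ we have $\Xi_b(x,y)=1-2\chi_E(y)$ for a.e.\ $y$ with $|x-y|\le\delta$. Thus, on $\Gamma$,
\begin{equation}\label{eq:onGamma}
\begin{aligned}
H_\eps(x)&=\frac1\eps\Big(\frac12-J_\eps\ast\chi_E(x)\Big)+O(e^{-c/\eps}),\\
H_{B,\eps}(x)&=-\frac1\eps\int_{\R^2}k_B(x,y)\chi_E(y)\,dy+O(e^{-c/\eps}).
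\end{aligned}
\end{equation}

\begin{lemma}[expansion of the nonlocal curvatures]\label{lem:expansion}
There are smooth functions $H$, $H^{(2)}$, $H_B$ of $(t,x)$, independent of $\eps$ and supported in $\{|\sd|\le5\delta\}$, such that uniformly on $[0,T]\times\Omega$
\[
H_\eps=H+\eps^2H^{(2)}+O(\eps^4),\qquad H_{B,\eps}=H_B+O(\eps^2).
\]
On $\Gamma$ we have $H=\frac14\kappa$ and $H^{(2)}=\frac3{16}\big(\kappa_{ss}+\frac12\kappa^3\big)$.
\end{lemma}

\begin{proof}
Both $H_\eps$ and $H_{B,\eps}$ vanish unless $|\sd(x)|<5\delta$. For such $x$, for $\omega\in\mathbb S^1$, and for $|r|\le\delta$, set
\[
p(x,r,\omega):=\int_0^1\omega\cdot\nabla\sd(x+\lambda r\omega)\,d\lambda,\qquad
m_B(x,r,\omega):=\int_0^1\omega\cdot DB(x+\lambda r\omega)\,\omega\,d\lambda .
\]
If $y=x+r\omega$ with $r>0$, then
\[
\sd(y)-\sd(x)=rp,\qquad k_B(x,y)=\eps^{-2}(r/\eps)J'(r/\eps)\,m_B .
\]
At $r=0$, the function $p=\omega\cdot\nabla\sd(x)$ has exactly two zeros on $\mathbb S^1$, and they are simple. By the implicit function theorem, this persists for $|r|\le r_0$ with a uniform $r_0>0$, and the zeros depend smoothly on $(t,x,r)$. Therefore, for $(m,b)=(1,\beta)$ and for $(m,b)=(m_B,\tilde\beta)$, the function
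\[
A(x,r):=\int_{\mathbb S^1}m\;b(x)\,b(x+r\omega)\sign p(x,r,\omega)\,d\omega
\]
is smooth in $(t,x,r)$ for $|r|\le r_0$. The substitution $(r,\omega)\mapsto(-r,-\omega)$ changes the sign of $p$ and leaves the other factors unchanged. So $A$ is odd in $r$, and $A=a_1r+a_3r^3+O(r^5)$ with smooth coefficients.

We integrate in polar coordinates. The region $r>r_0$ contributes $O(e^{-c/\eps})$. This gives both expansions, with
\[
H=\frac{a_1}2\int_0^\infty r^2J\,dr=\frac{a_1}8,\qquad
H^{(2)}=\frac{a_3}2\int_0^\infty r^4J\,dr=\frac{9a_3}8
\]
in the case $m=1$. Here we used $\int_0^\infty r^2K_0\,dr=\pi/2$ and $\int_0^\infty r^4K_0\,dr=9\pi/2$.

It remains to compute $a_1$ and $a_3$ at $x=\gamma(0)\in\Gamma$. For small $s>0$, the chord from $x$ to $\gamma(\pm s)$ has length $r=s-\kappa^2s^3/24+O(s^4)$. Its angle with $\pm\tau$, measured towards $E$, is
\[
\alpha_\pm=\frac\kappa2s\pm\frac{\kappa_s}6s^2+\frac{\kappa_{ss}}{24}s^3+O(s^4)
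=\frac\kappa2r\pm\frac{\kappa_s}6r^2+\Big(\frac{\kappa_{ss}}{24}+\frac{\kappa^3}{48}\Big)r^3+O(r^4).
\]
The circle of radius $r$ about $x$ meets $E$ in an arc of angle $\pi-\alpha_+-\alpha_-$, so $A=2(\alpha_++\alpha_-)$. Hence $a_1=2\kappa$ and $a_3=\frac16(\kappa_{ss}+\frac12\kappa^3)$.
\end{proof}

The kernel $k_B$ is not pointwise bounded by a multiple of $J_\eps$. We compare the two functionals by splitting each pair of points at a midpoint.

\begin{lemma}[comparison of the defects]\label{lem:midpoint}
We have $|\scD_B[\chi]|\le C\scD[\chi]+Ce^{-c/\eps}$.
\end{lemma}

\begin{proof}
Since $e_{\tilde\beta}(x,y)\le2(\chi(x)+\chi(y))$, the pairs with $|x-y|>\delta$ contribute at most $Ce^{-c/\eps}$. To each remaining pair we assign a point $z$ such that
\begin{equation}\label{eq:midpoint}
|x-z|,\,|z-y|\le\tfrac23|x-y|,\qquad e_{\tilde\beta}(x,y)\le2e_\beta(x,z)+2e_\beta(z,y).
\end{equation}

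If $|\sd(x)|\ge3\delta$, take $z=(x+y)/2$. Then $\beta$ vanishes at $x$, $y$ and $z$, and \eqref{eq:midpoint} follows from the triangle inequality.

If $|\sd(x)|<3\delta$, the segment $[x,y]$ lies in $\{|\sd|<4\delta\}$, where $\tilde\beta=1$. Let $z$ be the midpoint of $x$ and $y$ in the coordinates $(s,r)\mapsto\gamma(s)+r\nu(s)$. These coordinates change lengths by factors between $\frac9{10}$ and $\frac{11}{10}$, which gives the first part of \eqref{eq:midpoint}. Suppose that $e_{\tilde\beta}(x,y)>0$. Up to exchanging $x$ and $y$, this means $\chi(x)=1$, $\chi(y)=0$ and $\sd(y)\le\sd(x)$. On one of the ordered pairs $(x,z)$ and $(z,y)$, the function $\chi$ takes the values $(1,0)$. Since $\sd(y)\le\sd(z)\le\sd(x)$, we have $e_\beta\ge1$ on that pair. As $e_{\tilde\beta}\le2$, this proves the second part of \eqref{eq:midpoint}.

In each of the two cases, the maps $(x,y)\mapsto(x,z)$ and $(x,y)\mapsto(z,y)$ are injective and have Jacobian bounded below. The asymptotics of $K_0$ and $K_1=-K_0'$ at $0$ and at $\infty$ give $r|J'(r)|\le CJ(2r/3)$ for all $r>0$. Since $J$ is decreasing, \eqref{eq:midpoint} implies
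\[
|k_B(x,y)|\le C\min\{J_\eps(x-z),J_\eps(z-y)\}.
\]
Multiply this by the second inequality of \eqref{eq:midpoint}, integrate, and change variables.
\end{proof}

Let $\rho=\chi_{E_\eps}$ and $w:=\rho-\chi_E$. By \eqref{eq:calibration}, \eqref{eq:expsmall} and the two lemmas,
\begin{equation}\label{eq:linearization}
\Big|\scP_B[\rho]-\scP_B[\chi_E]-\int wH_B\,dx\Big|\le C\big(\scD[\rho]+\eps^2\|w\|_{L^1}+e^{-c/\eps}\big).
\end{equation}

\subsection{The upper bound}
Set $\zeta:=H-\vartheta$ and $B:=\nabla^\perp\zeta$. On $\Gamma$ we have $\zeta=\kappa/4$, so $B\cdot\nu=-\partial_s\zeta=V$. Hence the area-preserving flow $\Phi_t$ of $B$ carries $E(0)$ to $E(t)$.

\textbf{Step 1:} (Identification of $H_B$) Let $x(t)=\Phi_t(x_0)$ with $x_0\in\Gamma(0)$. Then
\[
(J_\eps\ast\chi_{E(t)})(x(t))=\int_{\R^2}J_\eps(\Phi_t(x_0)-\Phi_t(y))\,\chi_{E(0)}(y)\,dy .
\]
For fixed $\eps$, the function $|z||\nabla J_\eps(z)|$ is bounded and decays exponentially, so we may differentiate under the integral. The time derivative is $\int k_B(x(t),y)\chi_{E(t)}(y)\,dy$. We integrate in time, use \eqref{eq:onGamma} and Lemma \ref{lem:expansion}, and let $\eps\to0$. This shows that
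\[
\zeta(t,x(t))-\zeta(0,x_0)=\int_0^tH_B(t',x(t'))\,dt' .
\]
Since $B\cdot\nabla\zeta=0$, we conclude that $H_B=\partial_t\zeta$ on $\Gamma$. Consequently,
\begin{equation}\label{eq:HB}
|H_B-\partial_t\zeta|\le C\ell .
\end{equation}

\textbf{Step 2:} (Gronwall argument) Define
\[
\widetilde\scM:=\scG_\eps[\rho]-\scG_\eps[\chi_E]-\int w\zeta\,dx,\qquad Y:=\scD[\rho]+\scB .
\]
Then $\widetilde\scM(0)=0$. By \eqref{eq:calibration},
\[
\widetilde\scM=Y-\scD[\chi_E]+\int w(H_\eps-H)\,dx .
\]
By \eqref{eq:L1}, $\|w\|_{L^1}\le C\sqrt Y$. Together with \eqref{eq:expsmall} and Lemma \ref{lem:expansion}, this gives $Y\le2\widetilde\scM+C\eps^4$.

The change of variables $\Phi_t$ in \eqref{eq:Gpatch} gives $\frac d{dt}\scG_\eps[\chi_E]=\scP_B[\chi_E]$. Also $\frac d{dt}\int_E\zeta=\int_E\partial_t\zeta$, because $B\cdot\nabla\zeta=0$. Using Lemma \ref{lem:cons} and \eqref{eq:stress}, we obtain
\[
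\frac d{dt}\widetilde\scM=\scP_B[\rho]-\scP_B[\chi_E]-\int w\,\partial_t\zeta\,dx .
\]
By \eqref{eq:linearization} and \eqref{eq:HB}, the right-hand side is at most $C(Y+\eps^4)$. Gronwall's lemma now yields
\begin{equation}\label{eq:final}
\scD[\rho]+\scB\le C\eps^4\qquad\text{on }[0,T].
\end{equation}
Estimate \eqref{eq:patchrate} follows from \eqref{eq:L1}.

\subsection{The lower bound}
Let $\theta\in C_c^\infty(\Omega)$, and now take $B:=\nabla^\perp\theta$, so that $B\cdot\nu=-\partial_s\theta$ on $\Gamma$. By \eqref{eq:weak}, \eqref{eq:stress}, \eqref{eq:linearization} and \eqref{eq:final},
\[
\frac d{dt}\int\rho\,\theta\,dx=-\scP_B[\chi_E]+O\big(\|w\|_{L^1}+\eps^4\big).
\]
By \eqref{eq:stress} and the divergence theorem,
\[
-\scP_B[\chi_E]=\int_\Gamma\frac1\eps\Big(\frac12-J_\eps\ast\chi_E\Big)\partial_s\theta\,ds .
\]
On the other hand, \eqref{eq:P0} gives $\frac d{dt}\int_E\theta\,dx=\frac14\int_\Gamma\kappa\,\partial_s\theta\,ds$. We subtract, integrate in time, and apply \eqref{eq:onGamma} and Lemma \ref{lem:expansion}:
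\[
\int w(t)\,\theta\,dx=\frac{3\eps^2}{16}\int_0^t\!\!\int_{\Gamma(t')}\Big(\kappa_{ss}+\frac12\kappa^3\Big)\partial_s\theta\,ds\,dt'+O\Big(\sup_{[0,T]}\|w\|_{L^1}+\eps^4\Big).
\]
Suppose that $\sup_{[0,T]}\|w\|_{L^1}=o(\eps^2)$ along some sequence $\eps\to0$. Then the double integral vanishes for all $t\in[0,T]$ and all $\theta$. Differentiating at $t=0$ shows that $\kappa_{ss}+\frac12\kappa^3$ is constant on each component of $\Gamma(0)$. This proves the lower bound in Theorem \ref{thm:patch}.\qed

\end{document}
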